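\documentclass[12pt]{article}
\usepackage{amsmath, amssymb}

\title{Automorphism groups of compact complex manifolds.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Fact}[Theorem]{Fact}
\newtheorem{Question}[Theorem]{Question}
\newenvironment{proof}{\bigbreak \noindent {\bf Proof:}}{\hspace{\fill}$\dashv$ \bigbreak}

\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Mat}{\operatorname{Mat}}
\newcommand{\Aff}{\operatorname{Aff}}
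\newcommand{\Rad}{\operatorname{Rad}}

\begin{document}
\maketitle

\begin{abstract}
We prove that every complex Lie group with finitely many connected components is the full automorphism group of a compact complex manifold. This is a converse to the theorem of Bochner and Montgomery. In particular every finite-dimensional complex Lie algebra is the algebra of all holomorphic vector fields on such a manifold. So the Chevalley decomposition, obtained by Fujiki for automorphism groups of compact K\"ahler manifolds and by Pillay and Scanlon for all meromorphic groups, has no counterpart for automorphism groups in general.
\end{abstract}

\section{Introduction}

Let $X$ be a connected compact complex manifold. By $\Aut(X)$ we mean the group of all biholomorphic maps from $X$ to itself, and by $\Aut_0(X)$ its identity component. Bochner and Montgomery \cite{BM} proved in 1947 that $\Aut(X)$ is a complex Lie group. Our subject is the converse question of which complex Lie groups arise in this way.

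Let ${\mathcal C}$ be the class of holomorphic images of compact K\"ahler manifolds. For $X$ in ${\mathcal C}$ the possibilities are limited. Fujiki \cite{Fujiki,Fujiki2} showed that $\Aut_0(X)$ has a compactification to which the group law extends meromorphically. He also showed that it is \emph{regular}, that is, an extension of a complex torus by a linear algebraic group. (See also \cite{Lieberman}, and \cite{CKS} for a recent account.)

One wants to know how much of this remains true outside ${\mathcal C}$. For groups with a meromorphic group law, which are the groups definable in the structure of compact complex spaces, Pillay and Scanlon \cite{PS} gave a complete answer: all of them are regular. Their theorem does not cover automorphism groups, because $\Aut_0(X)$ need not be meromorphic. The Iwasawa manifold is a classical example where it is not regular. This leaves the question whether some weaker structure theorem holds. We show that none does.

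\begin{Theorem}
Let $G$ be a complex Lie group with finitely many connected components. Then there is a connected compact complex manifold $X$ such that $\Aut(X)$ is isomorphic to $G$ as a complex Lie group.
\end{Theorem}

\begin{Corollary}
Every finite-dimensional complex Lie algebra is isomorphic to the Lie algebra of all holomorphic vector fields on some compact complex manifold.
\end{Corollary}

The closest earlier results concern projective manifolds and open manifolds. Brion \cite{Brion} realized every connected complex algebraic group as $\Aut_0$ of a projective manifold. Florence \cite{Florence} realized every linear algebraic group as the full automorphism group of one. That does not extend to all algebraic groups: by Lombardo and Maffei \cite{LM}, an abelian variety is the full automorphism group of a projective manifold only if it has finitely many group automorphisms. Winkelmann \cite{Winkelmann} realized every connected real Lie group as the automorphism group of a Stein manifold. We know of no earlier result for compact manifolds and arbitrary Lie groups, even at the level of Lie algebras.

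As in \cite{Brion}, we make a larger group act and then cut it down by blowing up. There are two difficulties. First, $G$ need not be linear and its centre may have an arbitrary period lattice, so it is not clear that $G$ acts faithfully on any compact complex manifold. Second, the stabilizer of a subvariety in an algebraic group is algebraic, whereas we must cut out transcendental subgroups.

For the first difficulty we let $G$ act on a double coset space $M$ of a real Lie group which has a left-invariant complex structure. For the second we use integral local systems on $M$. Such a local system is remembered by the associated bundle of abelian varieties, and a holomorphic period map for it can be recorded by blowing up. We arrange that the fibres of the period map are exactly the orbits of $G$. Units of real quadratic fields let us express the exponential function in these terms.

Several ingredients are borrowed. Repeated blowing up was used by Lesieutre \cite{Lesieutre} to impose tangent conditions on a discrete automorphism group. Lemma 4.2 is a variant of the algebraic hull of Hochschild and Mostow \cite{HM}. Lemma 4.3 is a finite-dimensional form of the embedding of a group extension in a wreath product \cite{KK}. Complex manifolds built from quadratic units appear in \cite{Nakamura}.

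Section 2 collects the facts we quote and defines period data. In section 3 we turn a period datum into a compact manifold with the same automorphisms. In section 4 we construct a period datum for each $G$, which proves Theorem 1.1. Section 5 treats the class ${\mathcal C}$ and raises some questions.

\section{Preliminaries}

Manifolds are connected unless we say otherwise. Algebraic groups are linear, and complex unless called real. Our general references are \cite{Akhiezer}, \cite{Borel} and \cite{Hochschild}.

A holomorphic action of a complex Lie group $G$ on a compact manifold $X$ gives a holomorphic homomorphism $G\to\Aut(X)$. If $G$ has countably many components and this homomorphism is bijective, then it is an isomorphism, by the open mapping theorem.

The following comes from the canonical principalization of the ideal of $Z$ (\cite{BMil}, \cite{Wlod}). For (i), note that this ideal is not invertible at any point of $Z$.

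\begin{Fact}
Let $Z$ be an analytic subset of codimension at least $2$ in a compact complex manifold $Y$. There is a finite composite $X\to Y$ of blow-ups with smooth centres such that
\begin{itemize}
\item[(i)] it is an isomorphism over $Y\setminus Z$, and its fibres over $Z$ have positive dimension;
\item[(ii)] every automorphism of $Y$ preserving $Z$ lifts to $X$, and every holomorphic group action on $Y$ preserving $Z$ lifts to a holomorphic action on $X$.
\end{itemize}
\end{Fact}

\begin{Fact}
\begin{itemize}
\item[(i)] A complex Lie group with finitely many components has a finite subgroup which meets every component.
\item[(ii)] Let $L$ be a simply connected complex Lie group, with Lie algebra $\mathfrak l$, radical $\Rad$, and $\mathfrak r=\operatorname{Lie}(\Rad)$. Then $\Rad\cap[L,L]=\exp[\mathfrak l,\mathfrak r]$, and $[\mathfrak l,\mathfrak r]$ acts nilpotently in every finite-dimensional representation of $\mathfrak l$.
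\item[(iii)] A connected complex Lie subgroup of an algebraic group has the same commutator subgroup as its Zariski closure.
\end{itemize}
\end{Fact}

For (i), a maximal compact subgroup meets every component, and one applies \cite[Lemme 5.11]{BS} to its complexification. Part (ii) is standard Levi theory, and (iii) is \cite[Corollary 7.9]{Borel}. For the next statements see \cite{PR}.

\begin{Fact}
\begin{itemize}
\item[(i)] For each $n\geq2$ there is a central division algebra $D$ of degree $n$ over $\Q(i)$. Identify $D\otimes_\Q\R$ with $\Mat_n(\C)$, and let $O$ be an order in $D$. Then $O\cap SL_n(\C)$ is a cocompact lattice in $SL_n(\C)$.
\item[(ii)] (Minkowski.) The elements of $GL_N(\Z)$ congruent to $1$ modulo $3$ form a torsion-free group.
\end{itemize}
\end{Fact}

For a real quadratic field $K\subset\R$, with ring of integers $O_K$, let $\Theta_K$ be the group of units congruent to $1$ modulo $3O_K$. It is infinite cyclic, so $E_K=\C^*/\Theta_K$ is an elliptic curve. If $K\neq K'$ then $\Theta_K\cap\Theta_{K'}=\{1\}$.

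\begin{Lemma}
Let $Z$ be a connected commutative complex Lie group. For all but finitely many $K$, no elliptic curve isogenous to $E_K$ has a nontrivial holomorphic homomorphism to $Z$.
\end{Lemma}
\begin{proof}
Pairwise nonisogenous elliptic subgroups of $Z$ generate a torus isogenous to their product. So at most $\dim Z$ isogeny classes occur in $Z$. It is enough to show that no three of the $E_K$ are isogenous.

Let $\epsilon$ generate $\Theta_K$, with $|\epsilon|>1$, and put $y_K=\log|\epsilon|/2\pi$. Then $E_K$ is isogenous to $\C/(\Z+iy_K\Z)$, and $y_K/y_{K'}$ is irrational for $K\neq K'$. If $E_K$ and $E_{K'}$ are isogenous, then $iy_{K'}(ciy_K+d)=aiy_K+b$ for some integers with $ad\neq bc$. The imaginary parts give $a=d=0$, and the real parts then give $y_Ky_{K'}\in\Q$. This cannot hold for two different fields $K'$.
\end{proof}

We now define the objects which link the two halves of the proof.

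\begin{Definition}
A period datum consists of
\begin{itemize}
\item[(i)] algebraic groups $\cH\subseteq\cG\subsetneq GL_N(\C)$, with $N\geq2$;
\item[(ii)] a subgroup $\Delta$ of $\cG\cap GL_N(\Z)$ which contains every element of $\cG\cap GL_N(\Z)$ congruent to $1$ modulo $3$;
\item[(iii)] a complex manifold $\Omega$, possibly disconnected, on which $\Delta$ acts holomorphically, freely and properly discontinuously, with $M=\Delta\backslash\Omega$ compact and connected;
\item[(iv)] a $\Delta$-equivariant holomorphic map $\phi:\Omega\to\cG/\cH$.
\end{itemize}
The datum is admissible if there is an elliptic curve $E$ without complex multiplication such that every holomorphic map $E\to M$ is constant. An automorphism of the datum is a biholomorphic map $f:\Omega\to\Omega$ which commutes with $\Delta$ and satisfies $\phi\circ f=\phi$.
\end{Definition}

No transversality or polarization condition is imposed on $\phi$.

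\section{Rigidification}

The aim of this section is the following.

\begin{Theorem}
For every admissible period datum there is a compact complex manifold $X$ and an isomorphism from the automorphism group of the datum onto $\Aut(X)$. Under this isomorphism, a holomorphic action of a complex Lie group by automorphisms of the datum gives a holomorphic action on $X$.
\end{Theorem}

\begin{proof}

\noindent\emph{Step 1.} Construction of $X$.

Let $E$ be as in Definition 2.5. Put $\Lambda=\Mat_N(\Z)\oplus\Z e$ and $\Lambda_\C=\Lambda\otimes\C$. Let $GL_N$ act by left multiplication on the first summand and fix $e$. The abelian variety $B=\Lambda\otimes E$ has $GL(\Lambda)$ as its group of automorphisms fixing $0$. Put
\[
Y=\Delta\backslash(\Omega\times B).
\]
This is a compact manifold, and a bundle over $M$ with fibre $B$. We write $[\omega,y]$ for its points.

Let $k=N+3$. Choose $\Z$-linearly independent points $x_1,\ldots,x_k$ of $E$, and a point $\theta\in E$ of order $3$. Define finite $\Delta$-invariant subsets of $B$ by
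\[
\Sigma_j=\{e\otimes x_j\}\quad(j<k),\qquad
\Sigma_k=\{\delta\otimes\theta+e\otimes x_k:\delta\in\Delta\}.
\]
They give disjoint submanifolds $S_j=\Delta\backslash(\Omega\times\Sigma_j)$ of $Y$. Let $Y_1$ be the blow-up of $Y$ along their union. For $j<k$ the exceptional divisor over $S_j$ is
\[
D_j=\Delta\backslash(\Omega\times\PP(\Lambda_\C)),
\]
where $\PP$ denotes the space of lines. We choose a subset $Z_j$ of each $D_j$.

For $j\leq N$ let $C_j\subset\Mat_N(\C)$ consist of the matrices which vanish outside the $j$th column. Let $C_{N+1}$ consist of the matrices with all columns equal. For $j\leq N+1$ put $Z_j=\Delta\backslash(\Omega\times\PP(C_j))$.

For a coset $c\in\cG/\cH$, let $\overline c$ be the closure in $\PP(\Lambda_\C)$ of $\{[g+e]:g\in c\}$. It is a proper subvariety, and $\overline{gc}=g\overline c$ for $g\in\cG$. Since $c$ is closed in $GL_N(\C)$, an invertible matrix $g$ has $[g+e]\in\overline c$ only if $g\in c$. Put
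\[
Z_{N+2}=\Delta\backslash\{(\omega,z):z\in\overline{\phi(\omega)}\}.
\]
This set is analytic. Indeed, locally $\phi(\omega)=\sigma(\omega)\cH$ for a holomorphic map $\sigma$ into $\cG$, and the condition reads $\sigma(\omega)^{-1}z\in\overline\cH$.

The union $Z$ of the $Z_j$ has codimension at least $2$ in $Y_1$. Let $X\to Y_1$ be given by Fact 2.1.

\medskip\noindent\emph{Step 2.} Automorphisms of the datum act on $X$.

If $f$ is an automorphism of the datum, then $[\omega,y]\mapsto[f(\omega),y]$ is an automorphism of $Y$ preserving each $S_j$. Its lift to $Y_1$ preserves $Z$, so it lifts to $X$. Holomorphic actions lift in the same way. The resulting homomorphism to $\Aut(X)$ is injective, because $\Delta$ acts freely on $\Omega$ and faithfully on $B$.

\medskip\noindent\emph{Step 3.} Every $\psi\in\Aut(X)$ arises in this way.

\medskip\noindent\emph{Claim 1.} $\psi$ descends to an automorphism $\overline\psi$ of $Y$ which permutes the fibres of $Y\to M$ and preserves $\bigcup S_j$. The lift of $\overline\psi$ to $Y_1$ preserves $Z$.

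\smallskip
Since $E$ maps onto $\PP^1$, the manifold $M$ contains no rational curve. Hence neither does $Y$. The map $X\to Y$ is a composite of blow-ups whose nontrivial fibres are projective spaces. So every holomorphic map $X\to Y$ factors through it. Applying this to $\psi$ and $\psi^{-1}$ gives $\overline\psi$.

The set $\bigcup S_j$ is where $X\to Y$ has fibres of positive dimension, so it is preserved. Thus $\overline\psi$ lifts to $Y_1$, compatibly with $\psi$, and the lift preserves $Z$ by Fact 2.1(i). Finally $B$ is a power of $E$, so every holomorphic map $B\to M$ is constant. Therefore $\overline\psi$ and its inverse take fibres into fibres. This proves Claim 1.

\medskip
For $\omega\in\Omega$, choose $\omega'\in\Omega$ so that $\overline\psi$ takes the fibre determined by $\omega$ to the one determined by $\omega'$. Then
\[
\overline\psi[\omega,y]=[\omega',\alpha y+\beta]
\]
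with $\alpha\in GL(\Lambda)$ and $\beta\in B$. Locally we may choose $\omega'$ holomorphically in $\omega$, and then $\alpha$ is locally constant.

\medskip\noindent\emph{Claim 2.} We have $\alpha e=e$ and $\beta=0$, and $\alpha$ preserves each $\Sigma_j$.

\smallskip
The map $y\mapsto\alpha y+\beta$ preserves $\bigcup\Sigma_j$. Multiplying by $3$, we see that $y\mapsto\alpha y+3\beta$ permutes the points $e\otimes3x_j$, say by $j\mapsto j'$. So
\[
\alpha e\otimes3(x_i-x_j)=e\otimes3(x_{i'}-x_{j'})\qquad(i\neq j).
\]
As the $x_j$ are independent, $\alpha e=\pm e$. The minus sign would give $i'=j$ for every $j\neq i$, which is impossible since $k\geq3$. So $\alpha e=e$ and $j'=j$ for all $j$. Hence $y\mapsto\alpha y+\beta$ preserves each $\Sigma_j$, and the case $j=1$ gives $\beta=0$. This proves Claim 2.

\medskip\noindent\emph{Claim 3.} $\alpha$ is given by an element $\alpha_0$ of $\Delta$, and $\alpha_0\phi(\omega)=\phi(\omega')$.

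\smallskip
By Claims 1 and 2, the lift of $\overline\psi$ preserves each $D_j$ and each $Z_j$. On the fibres $\PP(\Lambda_\C)$ it acts by $\alpha$. So $\alpha$ preserves $C_1,\ldots,C_{N+1}$. It therefore acts on $\Mat_N(\Z)$ as left multiplication by some $\alpha_0\in GL_N(\Z)$.

From $Z_{N+2}$ we get $\alpha_0\overline{\phi(\omega)}=\overline{\phi(\omega')}$. Keeping only the points $[g+e]$ with $g$ invertible, we get $\alpha_0\phi(\omega)=\phi(\omega')$ as subsets of $GL_N(\C)$. In particular $\alpha_0\in\cG$. Since $\Sigma_k$ is preserved, $\alpha_0\equiv\delta$ modulo $3$ for some $\delta\in\Delta$. By Definition 2.5(ii), $\delta^{-1}\alpha_0\in\Delta$. This proves Claim 3.

\medskip
Put $f(\omega)=\alpha_0^{-1}\omega'$. Then $\overline\psi[\omega,y]=[f(\omega),y]$ for all $y$, and this property determines $f(\omega)$. It follows that $f$ is well defined, holomorphic and $\Delta$-equivariant, and $\phi\circ f=\phi$ by Claim 3. The same construction applied to $\psi^{-1}$ gives the inverse of $f$. So $f$ is an automorphism of the datum, and it induces $\psi$.
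\end{proof}

\section{Lattices}

Throughout this section $G$ is a complex Lie group with finitely many components, and $Q=G/G^0$. By Theorem 3.1, the next result implies Theorem 1.1.

\begin{Theorem}
There is an admissible period datum, together with a holomorphic action of $G$ on $\Omega$ which identifies $G$ with the automorphism group of the datum.
\end{Theorem}

We begin by describing a covering group of $G$ by exponential equations in an algebraic group. Below, $\exp:\C^r\to(\C^*)^r$ is taken coordinatewise.

\begin{Lemma}
There are an algebraic group $H=H^0\rtimes F$ with $F$ finite, a homomorphism $q:H\to Q$ trivial on $H^0$, an action of $Q$ by permutations on some set $\{1,\ldots,r\}$, and algebraic homomorphisms
\[
\ell:H^0\to\C^r,\qquad\chi:H^0\to(\C^*)^r,
\]
with the following properties. Let $W_0$ be the unipotent part of the centre of $H^0$, which is a vector group.
\begin{itemize}
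\item[(i)] Conjugation by $h\in H$ permutes the components of $\ell$ and of $\chi$ according to $q(h)$. The conjugation action of $H$ on $W_0$ factors through an action of $Q$.
\item[(ii)] The closed subgroup
\[
\widetilde G=\{h\in H^0:\chi(h)=\exp\ell(h)\}\rtimes F
\]
has a holomorphic homomorphism onto $G$, compatible with the maps to $Q$, whose kernel $\Pi$ is discrete.
\item[(iii)] $\Pi$ has a subgroup $\Pi_1$ of finite index which is contained in $W_0$ and is normal in $H$.
\end{itemize}
\end{Lemma}
\begin{proof}
Let $F\subseteq G$ be a finite subgroup meeting every component. It acts on the universal cover $\widetilde G^0$ of $G^0$. The group $\widetilde G=\widetilde G^0\rtimes F$ maps onto $G$, with discrete kernel $\Pi$.

Let $\Rad$ be the radical of $\widetilde G^0$. The quotient $S=\widetilde G^0/\Rad$ is semisimple, so it is algebraic and has finite centre. The abelianization $\mathfrak a$ of $\widetilde G^0$ is a vector group. Put $\Pi_1=\Pi\cap\Rad$. It is central in $\widetilde G^0$, stable under $F$, and of finite index in $\Pi$.

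By Ado's theorem and induction from $\widetilde G^0$, there is a holomorphic representation $\rho:\widetilde G\to GL_m(\C)$ with injective differential. Let $H_1$ be the Zariski closure of the image of $\widetilde G^0$ in $GL_m(\C)\times\mathfrak a\times S$. The group $F$ acts algebraically on $H_1$. The Zariski closure of the image of $\Pi_1$ is central and $F$-stable. Let $C$ be its group of semisimple elements, and put
\[
H^0=H_1/C,\qquad H=H^0\rtimes F.
\]
Let $q$ be the composite $H\to F\to Q$. The image of $\Pi_1$ in $H^0$ is central and unipotent. The group $C$ projects trivially to $\mathfrak a$ and to $S$, so these two projections are defined on $H^0$.

The map $\widetilde G^0\to H^0$ is injective. For an element of its kernel lies in $\Rad\cap[\widetilde G^0,\widetilde G^0]$. By Fact 2.2(ii) it is $\exp\xi$ with $d\rho(\xi)$ nilpotent. Its image under $\rho$ is semisimple, since it comes from $C$, and is also unipotent. So $d\rho(\xi)=0$ and $\xi=0$.

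By Fact 2.2(iii), $\widetilde G^0$ and $H^0$ have the same commutator subgroup. So $\mathfrak a$ embeds as a Zariski dense subgroup of $H^0/[H^0,H^0]$, which is the product of a vector group and an algebraic torus $T_0$. The linear map from $\mathfrak a$ to the vector group is onto, by density. It is injective because $H^0\to\mathfrak a$ supplies a left inverse. Hence
\[
H^0/[H^0,H^0]=\mathfrak a\times T_0,
\]
and $\widetilde G^0$ is the preimage of the graph of a holomorphic homomorphism $\mathfrak a\to T_0$.

Choose a finite $F$-stable set $\chi_1,\ldots,\chi_r$ generating the character group of $T_0$. On $\widetilde G^0$ we have $\chi_j=e^{\ell_j}$ for a unique linear form $\ell_j$ on $\mathfrak a$. We regard $\ell_j$ and $\chi_j$ as functions on $H^0$. Then $\widetilde G^0$ is defined by $\chi=\exp\ell$, which gives (ii) and (iii).

By uniqueness, $F$ permutes the $\ell_j$ as it permutes the $\chi_j$. An element of $F\cap G^0$ acts on $\widetilde G^0$ by an inner automorphism, hence by density also on $H^0$. So it acts trivially on $W_0$ and on the characters. This gives (i).
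\end{proof}

Next we represent $H$ by affine maps, with $W_0$ acting by translations. For $V=\Mat_n(\C)$, let $A$ be the group of maps
\[
v\mapsto sv+v_0,\qquad s\in SL_n(\C),\ v_0\in V.
\]
It is a simply connected algebraic group, equal to its commutator subgroup. A lattice in a vector space will always mean a lattice of full real rank.

\begin{Lemma}
There are an integer $n\geq2$, a complex $Q$-module $W\supseteq W_0$, and a faithful algebraic action of $H$ on $V\times W$ of the form
\[
h(v,w)=\bigl(a_h(v),\ q(h)w+b_h(v)\bigr),
\]
with $a_h\in A$ and $b_h:V\to W$ complex affine, in which each $w\in W_0$ acts as translation by $(0,w)$. Moreover $W$ has a $Q$-stable lattice $L_W$ containing $\Pi_1$ as a direct summand.
\end{Lemma}
\begin{proof}
The $W_0$-torsor $H\to H/W_0$ has affine base, so is trivial. Thus there is a morphism $\zeta:H\to W_0$ with $\zeta(wh)=w+\zeta(h)$ for $w\in W_0$. For $h\in H$ the function
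\[
b_h(x)=\zeta(hx)-q(h)\zeta(x)
\]
depends only on the class of $x$ in $H/W_0$. It is regular in $(h,x)$, so the components of all the $b_h$ span a finite-dimensional space. Enlarge this to a finite-dimensional translation-invariant space $I$ of regular functions on $H/W_0$ which contains $1$ and generates the coordinate ring.

Evaluation embeds $H/W_0$ in the affine space $V_0=\{\lambda\in I^*:\lambda(1)=1\}$, and the image spans $V_0$. Left translation extends to an affine action $h\mapsto a_h$ on $V_0$, with kernel $W_0$. Each $b_h$ extends uniquely to an affine map $V_0\to W_0$. The displayed formula defines an action on $V_0\times W_0$, because it describes left translation on the spanning subset $H\cong(H/W_0)\times W_0$. This action is faithful, and $b_w$ is the constant $w$ for $w\in W_0$.

Choose an origin in $V_0$ and adjoin further coordinates, one of them acted on by the inverse determinant. We then have an affine action on $\C^n$, $n\geq2$, with linear parts in $SL_n(\C)$. Extend it to $V$ by letting the linear part act on every column and adding the translation part to the first. Extend $b_h$ by the equivariant projection $V\to V_0$.

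Embed the $Q$-module $W_0$ in $W=\C[Q]^d$, where $d$ is so large that $\Pi_1\otimes\Q$ also embeds in $\Q[Q]^{2d}$. The same formula gives an action on $V\times W$. As $\Pi_1$ is discrete, its real span in $W$ is $\Pi_1\otimes\R$. Choose a $Q$-stable real complement to this span. By semisimplicity it is isomorphic to $J\otimes\R$, where $J$ is a complement to $\Pi_1\otimes\Q$ in $\Q[Q]^{2d}$. So it contains a $Q$-stable lattice. Let $L_W$ be the sum of that lattice and $\Pi_1$.
\end{proof}

\noindent{\bf Proof of Theorem 4.1.}
By Lemma 2.4 we may choose distinct real quadratic fields $K_1,K_2$ such that no elliptic curve isogenous to $E_{K_1}$ or $E_{K_2}$ has a nontrivial homomorphism to the centre of $G^0$. Choose $D$ and $O$ as in Fact 2.3, so that $O$ is a lattice in $V$.

\medskip\noindent\emph{Step I.} A real Lie group containing $\widetilde G$.

Let $\Aff_\R(V,W)$ be the space of \emph{real} affine maps from $V$ to $W$. It is a complex vector space, through the complex structure of $W$. Put
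\[
U=\Aff_\R(V,W)\oplus\C^{2r},\qquad T=(\C^*)^{2r},
\]
and let $t:U\to\C^{2r}$ be the projection. Let $(a,q)\in A\times Q$ act on $\Aff_\R(V,W)$ by $b\mapsto q\circ b\circ a^{-1}$. On $\C^{2r}$ and $T$, let $A$ act trivially and let $Q$ permute each of the two blocks of $r$ coordinates. Form the real Lie group
\[
P=(U\times T)\rtimes(A\times Q),
\]
with multiplication
\[
(u,\tau,a,q)(u',\tau',a',q')=(u+{}^{aq}u',\ \tau\cdot{}^q\tau',\ aa',\ qq').
\]
The underlying set of $P$ is a complex affine variety, and left multiplications are automorphisms of it. Right multiplications need not be holomorphic.

By Lemmas 4.2(i) and 4.3, $H$ embeds as a closed subgroup of $P$. For $h=h^0f$, with $h^0\in H^0$ and $f\in F$, the embedding is
\[
h\mapsto\Bigl(\bigl(b_h\circ a_h^{-1},\ell(h^0),\ell(h^0)\bigr),\ \bigl(\chi(h^0),\chi(h^0)\bigr),\ a_h,\ q(h)\Bigr).
\]
For a \emph{complex} affine map $b$ and any $v\in V$, the value $b(a^{-1}v)$ is a regular function of $(a,b)$. Hence right multiplication $P\times H\to P$ is a complex algebraic action. The subgroup $W_0$ lands in $U$, by $w\mapsto(w,\ell(w),\ell(w))$. Both $\Pi_1$ and its real span are normal in $P$.

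Put $\Theta=\Theta_{K_1}^r\times\Theta_{K_2}^r\subset T$, and
\[
P'=\{(u,\tau,a,q)\in P:\tau\exp(-t(u))\in\Theta\}.
\]
This is a closed subgroup and a complex submanifold of $P$. Its identity component is identified with $U\rtimes A$ by forgetting $\tau$, and its group of components is $\Theta\rtimes Q$. An element $h^0f$ of $H$ lies in $P'$ exactly when $\chi(h^0)\exp(-\ell(h^0))$ lies in both $\Theta_{K_1}^r$ and $\Theta_{K_2}^r$. These groups meet trivially, so
\begin{equation}\label{meet}
H\cap P'=\widetilde G.
\end{equation}

Put $\Omega=P'/\Pi$. Right multiplication gives a free and proper holomorphic action of $G=\widetilde G/\Pi$ on $\Omega$. So $\Omega\to\Omega/G$ is a holomorphic principal bundle.

\medskip\noindent\emph{Step II.} The discrete group.

Let $\Gamma_A\subset A$ consist of the maps $v\mapsto sv+v_0$ with $s\in(1+3O)\cap SL_n(\C)$ and $v_0\in3O$. By Fact 2.3 it is a cocompact lattice in $A$. The group
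\[
L_U=\{b\in\Aff_\R(V,W):b(O)\subseteq L_W\}\oplus\exp^{-1}(\Theta)
\]
is a lattice in $U$, stable under $\Gamma_A\times Q$. It contains $\Pi_1$, since $\exp\ell=\chi=1$ on $\Pi_1$. Evaluation $b\mapsto b(0)$ carries $\Pi_1$ isomorphically onto a direct summand of $L_W$, so $\Pi_1$ is a direct summand of $L_U$. Put
\[
L=3L_U+\Pi_1,\qquad
\Gamma=(L\times\Theta)\rtimes(\Gamma_A\times Q),\qquad
\Delta=\Gamma/\Pi_1.
\]
Then $\Gamma$ is a discrete subgroup of $P'$ which meets every component, and
\[
M_1=\Gamma\backslash P'=(L\rtimes\Gamma_A)\backslash(U\rtimes A).
\]
So $M_1$ is a holomorphic bundle over $M_0=\Gamma_A\backslash A$ with fibre the torus $U/L$. In particular it is compact and connected. The group $\Delta$ acts on $\Omega$ on the left, commuting with $G$. The action is properly discontinuous, because $\Pi/\Pi_1$ is finite.

We now give $\Delta$ an integral representation. Consider the real algebraic group
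\[
R=(U\times T')\rtimes(A\times Q),\qquad
T'=\bigl((K_1\otimes\R)^\times\bigr)^r\times\bigl((K_2\otimes\R)^\times\bigr)^r,
\]
and its complexification $R_\C$. We regard $\Gamma$ also as a subgroup of $R$. Put
\[
\Xi=(L_U/\Pi_1)\oplus O\oplus\Z\oplus(O_{K_1}^r\oplus O_{K_2}^r)\oplus\Z[Q]\ \cong\ \Z^N.
\]
Let $(u,\eta,a,q)\in R$, with $a(v)=sv+v_0$, act on $\Xi\otimes\R$ by
\[
(y,v,z,\mu,\kappa)\mapsto({}^{aq}y+zu,\ sv+zv_0,\ z,\ \eta\cdot{}^q\mu,\ q\kappa).
\]
The complexified representation has kernel $\Pi_1\otimes\C$. Its image is an algebraic group $\cG\subsetneq GL_N(\C)$, whose group of real points is $R/(\Pi_1\otimes\R)$.

By the formula, $\Delta$ embeds in $\cG\cap GL_N(\Z)$. Also by the formula, the image of $(u,\eta,a,q)$ is in $GL_N(\Z)$ and congruent to $1$ modulo $3$ if and only if
\[
q=1,\qquad a\in\Gamma_A,\qquad\eta\in\Theta,\qquad u\in3L_U+\Pi_1\otimes\R.
\]
So these matrices form the kernel of $\Delta\to Q$. This gives Definition 2.5(ii), and by Fact 2.3(ii) this kernel is torsion-free.

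It follows that $\Delta$ acts freely on $\Omega$. Indeed, suppose $\gamma x=x\pi$ with $\gamma\in\Gamma$, $x\in P'$ and $\pi\in\Pi$. Then $\gamma=x\pi x^{-1}$ has trivial image in $Q$, and some power of $\gamma$ lies in $\Pi_1$. So $\gamma\in\Pi_1$. Therefore $M=\Delta\backslash\Omega$ is a compact connected manifold, and $M_1\to M$ is a finite unramified covering.

\medskip\noindent\emph{Step III.} The period map.

The inclusions $K_i\subset\R$ give a homomorphism $R\to P$, so $R$ acts on $P$ by left multiplication. The formulas for this action are complex regular in the variable from $P$, with coefficients which are regular functions on the real algebraic group $R$. So it extends to an algebraic action of $R_\C$ on the complex variety $P$.

The extended action commutes with the right action of $H$, since $R$ is Zariski dense in $R_\C$. It is transitive: $U\rtimes(A\times Q)$ lies in $R$, and the complexification of $T'$ acts through a surjection onto $T$. Put
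\[
\cH'=\{x\in R_\C:x\cdot1\in H\}.
\]
As the two actions commute, this is an algebraic subgroup. It contains the stabilizer of $1\in P$. It contains $\Pi_1\otimes\R\subseteq W_0$, hence also the Zariski closure $\Pi_1\otimes\C$. Let $\cH$ be its image in $\cG$. We obtain a $\Gamma$-equivariant morphism
\[
P\cong R_\C/\operatorname{Stab}(1)\longrightarrow R_\C/\cH'=\cG/\cH,
\]
whose fibres are the cosets $xH$. Its restriction to $P'$ induces a $\Delta$-equivariant holomorphic map $\phi:\Omega\to\cG/\cH$. We now have a period datum. By (\ref{meet}),
\begin{equation}\label{fibres}
\text{the nonempty fibres of $\phi$ are exactly the orbits of $G$.}
\end{equation}

\medskip\noindent\emph{Step IV.} The datum is admissible.

A map from an elliptic curve to $M$ lifts to a map from an isogenous curve to $M_1$. So it suffices to show that only countably many elliptic curves have a nonconstant map to $M_1$. The torus $U/L$ has only countably many elliptic subgroups, so we need only consider nonconstant maps to $M_0$.

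Let the curve be $\C/(\Z+\nu\Z)$, and lift the map to $\sigma:\C\to A$. We view $A$ as a matrix group. The function $\sigma^{-1}\sigma'$ is doubly periodic, hence constant. So $\sigma(z)=\exp(z\xi)\sigma(0)$ for some $\xi\neq0$, and both $\exp\xi$ and $\exp(\nu\xi)$ lie in the countable group $\Gamma_A$.

If $\xi$ has a nonzero eigenvalue, then $\nu$ is a ratio of logarithms of eigenvalues of these two elements. If $\xi$ is nilpotent, then $\xi$ and $\nu\xi$ are their nilpotent logarithms. Either way there are only countably many possible $\nu$.

\medskip\noindent\emph{Step V.} Every holomorphic map $g:M\to G$ is constant.

Pull $g$ back to $M_1$, and translate it so that it takes the value $1$ somewhere. The matrix-valued function $\operatorname{Ad}\circ g$ is constant. So $g$ takes values in the identity component $Z$ of the centre of $G^0$. Lift it to a holomorphic map $\tilde g:U\times A\to\operatorname{Lie}(Z)$. Then
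\[
\tilde g(\gamma x)=\tilde g(x)+c(\gamma)
\]
for a homomorphism $c:L\rtimes\Gamma_A\to\pi_1(Z)\subset\operatorname{Lie}(Z)$. For fixed $a$, the derivative of $u\mapsto\tilde g(u,a)$ is $L$-periodic, hence constant. Thus
\[
\tilde g(u,a)=\lambda(u)+\tilde g(0,a),
\]
where $\lambda$ is complex linear and agrees with $c$ on $L$. Since $c$ is invariant under conjugation, $\lambda({}^au-u)=0$ for all $a\in\Gamma_A$ and $u\in U$.

Take for $a$ a nontrivial translation. The differences ${}^ab-b$ then give all constant maps $V\to W$. Next take $a(v)=sv$ with $s\neq1$. The element $s^{-1}-1$ is invertible in the division algebra $D$, so the differences ${}^ab-b$ give all real linear maps $V\to W$. Hence $\lambda$ vanishes on $\Aff_\R(V,W)$.

On each coordinate line of $\C^{2r}$, the map $\lambda$ induces a homomorphism to $Z$ from an elliptic curve isogenous to $E_{K_1}$ or $E_{K_2}$. It is trivial by the choice of these fields. So $\lambda=0$, and $\tilde g$ is a function on $A$.

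The derivatives of $\tilde g$ along left-invariant holomorphic vector fields descend to the compact manifold $M_0$, so they are constant. Hence $\tilde g$ is killed by all brackets of such fields. These brackets span the Lie algebra of $A$, so $\tilde g$ is constant.

\medskip\noindent\emph{Step VI.} The automorphisms of the datum.

Let $g\in G$ act on $\Omega$ by $x\mapsto xg^{-1}$. This is a faithful holomorphic action by automorphisms of the datum. Conversely, let $f$ be an automorphism of the datum. By (\ref{fibres}) and Step I, $f(x)=x\,g(x)$ for a unique holomorphic map $g:\Omega\to G$. Since $f$ commutes with $\Delta$, the map $g$ descends to $M$. By Step V it is constant. Theorem 4.1 is proved. \hspace{\fill}$\dashv$

\bigbreak
Theorems 3.1 and 4.1 give a holomorphic action of $G$ on a compact manifold $X$ for which $G\to\Aut(X)$ is bijective. This proves Theorem 1.1. Corollary 1.2 follows by taking the simply connected group with the given Lie algebra.

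\section{Further remarks and questions}

The groups of \cite{PS} are exactly the connected groups which can be realized inside ${\mathcal C}$. One direction is Fujiki's theorem, and the other is an adaptation of the method of \cite{Brion}.

\begin{Proposition}
A connected complex Lie group $G$ is isomorphic to $\Aut_0(X)$ for some manifold $X$ in ${\mathcal C}$ if and only if it is isomorphic, as a Lie group, to a meromorphic group.
\end{Proposition}
\begin{proof}
Necessity is in \cite{Fujiki,Fujiki2}. Let $G$ be a nontrivial meromorphic group. By \cite[Theorem 1.2, Remark 2.7, Fact 2.8]{PS}, it has a compactification $G^*$ in ${\mathcal C}$ to which left and right translations extend holomorphically. By equivariant resolution we may take $G^*$ smooth.

Choose $g_0=1,g_1,\ldots,g_k$ generating a dense subgroup of $G$. Choose distinct points $c_0,\ldots,c_k$ on a curve $C$ of genus $2$. Let $X$ be the blow-up of $G^*\times G^*\times C$ along the disjoint submanifolds
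\[
\{(x,xg_j,c_j):x\in G^*\},\qquad j=0,\ldots,k.
\]
Then $X$ is in ${\mathcal C}$. By Blanchard's lemma \cite[\S2.4]{Akhiezer}, $\Aut_0(X)$ is the identity component of the group of pairs in $\Aut_0(G^*)^2$ preserving each centre. Such a pair is $(f,f)$, where $f$ commutes with right translation by each $g_j$, and hence by all of $G$. So $f$ preserves the dense orbit $G$ and is a left translation. Conversely every left translation gives such a pair.
\end{proof}

\begin{Remark}
Two small groups already require manifolds outside ${\mathcal C}$. One is $\C^2\rtimes\C$, where $z$ acts with eigenvalues $e^z$ and $e^{\sqrt2z}$. The other is the complex Heisenberg group modulo an infinite cyclic central subgroup.

In each case the abelianization is a vector group, so regularity would force the whole group to be linear algebraic. The first is not, since its adjoint group is not algebraic. The second is not, since it is nilpotent and its commutator subgroup has torsion.
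\end{Remark}

Some condition on the components is needed in Theorem 1.1. By Mann and Su \cite{MS}, the elementary abelian $2$-groups acting faithfully on a given compact manifold have bounded rank. So even a finitely generated discrete group, such as $(\Z/2)\wr\Z$, may fail to occur. We have not determined which groups with infinitely many components do occur. Our construction also depends on a large fundamental group, which suggests the following.

\begin{Question}
Is every connected complex Lie group the automorphism group of a simply connected compact complex manifold?
\end{Question}

\begin{thebibliography}{99}

\bibitem{Akhiezer} D. Akhiezer, \emph{Lie Group Actions in Complex Analysis}, Vieweg, 1995.

\bibitem{BMil} E. Bierstone and P. Milman, Canonical desingularization in characteristic zero by blowing up the maximum strata of a local invariant, Invent. Math. 128 (1997), 207--302.

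\bibitem{BM} S. Bochner and D. Montgomery, Groups on analytic manifolds, Ann. of Math. 48 (1947), 659--669.

\bibitem{Borel} A. Borel, \emph{Linear Algebraic Groups}, second edition, Springer, 1991.

\bibitem{BS} A. Borel and J.-P. Serre, Th\'eor\`emes de finitude en cohomologie galoisienne, Comment. Math. Helv. 39 (1964), 111--164.

\bibitem{Brion} M. Brion, On connected automorphism groups of algebraic varieties, J. Ramanujan Math. Soc. 28A (2013), 41--54.

\bibitem{CKS} M. A. de Cataldo, Y.-J. Kim and C. Schnell, Meromorphic group actions and the support theorem for Lagrangian fibrations, arXiv:2607.12312.

\bibitem{Florence} M. Florence, Realisation of linear algebraic groups as automorphism groups, preprint, 2023.

\bibitem{Fujiki} A. Fujiki, On automorphism groups of compact K\"ahler manifolds, Invent. Math. 44 (1978), 225--258.

\bibitem{Fujiki2} A. Fujiki, On the Douady space of a compact complex space in the category ${\mathcal C}$, Nagoya Math. J. 85 (1982), 189--211.

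\bibitem{Hochschild} G. Hochschild, \emph{The Structure of Lie Groups}, Holden-Day, 1965.

\bibitem{HM} G. Hochschild and G. D. Mostow, Representations and representative functions of Lie groups, Ann. of Math. 66 (1957), 495--542.

\bibitem{KK} M. Krasner and L. Kaloujnine, Produit complet des groupes de permutations et probl\`eme d'extension de groupes III, Acta Sci. Math. (Szeged) 14 (1951), 69--82.

\bibitem{Lesieutre} J. Lesieutre, A projective variety with discrete, non-finitely generated automorphism group, Invent. Math. 212 (2018), 189--211.

\bibitem{Lieberman} D. Lieberman, Compactness of the Chow scheme: applications to automorphisms and deformations of K\"ahler manifolds, Lecture Notes in Math. 670, Springer, 1978, 140--186.

\bibitem{LM} D. Lombardo and A. Maffei, Abelian varieties as automorphism groups of smooth projective varieties, Int. Math. Res. Not. (2020), 1942--1956.

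\bibitem{MS} L. N. Mann and J. C. Su, Actions of elementary $p$-groups on manifolds, Trans. Amer. Math. Soc. 106 (1963), 115--126.

\bibitem{Nakamura} I. Nakamura, Complex parallelisable manifolds and their small deformations, J. Differential Geom. 10 (1975), 85--112.

\bibitem{PS} A. Pillay and T. Scanlon, Meromorphic groups, Trans. Amer. Math. Soc. 355 (2003), 3843--3859. Numbering follows the arXiv version of May 2000.

\bibitem{PR} V. Platonov and A. Rapinchuk, \emph{Algebraic Groups and Number Theory}, Academic Press, 1994.

\bibitem{Winkelmann} J. Winkelmann, Realizing connected Lie groups as automorphism groups of complex manifolds, Comment. Math. Helv. 79 (2004), 285--299.

\bibitem{Wlod} J. W{\l}odarczyk, Resolution of singularities of analytic spaces, Proceedings of G\"okova Geometry-Topology Conference 2008, 31--63.

\end{thebibliography}

\end{document}
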